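\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\mathrm d}
\newcommand{\ii}{\mathrm i}
\newcommand{\one}{\mathbf 1}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\Ima}{\operatorname{Im}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
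\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sD}{\mathsf D}
\newcommand{\sP}{\mathsf P}
\newcommand{\sV}{\mathsf V}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title[Flux laws for cubic SNLS]{Unconditional flux laws for the 3D damped--driven cubic nonlinear Schr\"odinger equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove flux laws for the defocusing cubic Schr\"odinger equation on the three-dimensional torus, driven by a fixed Brownian force on finitely many, and at least two, Fourier modes. No hypothesis is made on the stationary state. When weak linear friction is the only dissipation, every sequence of box sizes tending to infinity has a subsequence along which a nonzero constant flux of wave action reaches scales arbitrarily small relative to the box, while the mass and energy per unit volume stay bounded. On a fixed torus with hyperviscosity $\nu(-\Delta)^s$, $s\ge3$, the flux equals the full injection rate, up to a power of $\nu$, over an inertial range whose length is a power of $1/\nu$. In both cases we obtain an exact law for a fourth-order structure function.

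The first proof rests on a repulsion estimate for two noisy anharmonic oscillators, derived from a Fisher information identity. The second shows that the noise feeds the sound waves of a large wave field, and that by an Onsager-type estimate a regular field cannot dispose of this energy.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

When a nonlinear wave field is stirred at one scale, its conserved quantities are expected to cross a long range of other scales at a constant rate. For the cubic nonlinear Schr\"odinger equation (NLS) this expectation underlies the Kolmogorov--Zakharov theory \cite{ZLF}. It can be expressed as an exact relation for a fourth-order moment, the counterpart of Kolmogorov's $4/5$ law \cite{FV}. The kinetic equations of the theory have been derived for weak nonlinearity on kinetic time scales \cite{DH,GH}.

A flux law, however, is a property of a stationary state of the equation itself. Liu, Lu and Shi \cite{LLS} proved that the damped cubic NLS on $\T^3$ with saturating finite-rank noise has a unique, polynomially mixing invariant measure. They proposed this measure as the object from which flux laws should be extracted in a scaling limit. Bedrossian \cite{Bed} gave conditions under which limits of stationary NLS states carry a flux. These conditions are weak forms of anomalous dissipation, and they are assumed, as are the corresponding hypotheses for fluid models in \cite{BCPW,LLW}. The mass balance alone cannot decide the matter, since the linear equation satisfies the same balance and has no flux.

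We prove flux laws without such a hypothesis in two limits. Theorem~\ref{thm:friction} concerns the invariant measures of \cite{LLS}, with nothing added to the equation. The force acts at the scale of the box, the friction is small and fixed, and the box grows. A positive part of the injected wave action then escapes to scales arbitrarily small relative to the box. Theorem~\ref{thm:viscous} concerns a fixed box with vanishing hyperviscosity. There the whole input cascades, the errors are powers of the viscosity, and no large-scale damping is needed. Both theorems hold for all stationary measures as soon as two modes are forced, and both fail for one mode.

The first result turns chaos into a flux. If no wave action escaped, the dispersion would disappear in the limit, and the field would become a family of damped anharmonic oscillators, one at each point. Nearby oscillators receive almost the same noise, and we show that they nevertheless stay a fixed distance apart. This is incompatible with compactness in $L^2$. The mechanism is shear-induced chaos, proved at the level of Lyapunov exponents for the Hopf normal form in \cite{Bax,CE}. We work directly with the two-point motion. The idea of playing a Fisher information identity against a shear comes from \cite{BBP2}. That chaos can exclude compactness of stationary states was used for passive scalars in \cite{BBP1}.

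The second result uses sound waves. If the mass were as large as in the linear equation, the mass balance would make the normalized field regular. Such a field is a compressible flow at low Mach number, into whose acoustic modes the noise injects energy at a definite rate. A regular flow has no energy flux, and the viscosity is too weak to remove this energy, so the state cannot be stationary. Acoustic turbulence on a condensate is familiar in the physics literature \cite{PNO}. The proof combines the commutator estimates behind Onsager's theorem \cite{CET,CCFS}, the pressure multiplier of compressible fluid mechanics \cite{Lions}, and a weighted estimate in the manner of \cite{FGT}.

Earlier unconditional results for randomly forced NLS at small dispersion or viscosity include the lower bounds on high Sobolev norms of Kuksin \cite{Kuk} and Huang and Kuksin \cite{HK}. Such bounds do not imply a nonzero flux. Unconditional flux laws are known for the Burgers equation \cite{BK} and for passive scalars \cite{BBP1}.

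Our results have limits. The flux in Theorem~\ref{thm:friction} is obtained by compactness. It may depend on the subsequence, and we have no explicit lower bound for it. Theorem~\ref{thm:viscous} does not cover $s<3$, and in particular not ordinary viscosity. Both regimes are strongly nonlinear, and the wave action moves toward small scales. We do not derive the Kolmogorov--Zakharov spectra or the inverse cascade of the weakly nonlinear theory.

\section{Settings and main results}

We give $\T^3=(\R/2\pi\Z)^3$ its normalized measure. We write $\|\cdot\|_p$ for the $L^p$ norm, and
\[
 \|f\|=\|f\|_2,\qquad \la f,g\ra=\Rea\int f\cdot\bar g,\qquad |f|_\alpha=\|(-\Delta)^{\alpha/2}f\|.
\]
Let $e_k=e^{\ii k\cdot x}$, let $P_K$ be the projection onto the modes $|k|\le K$, and let $Q_K=\Id-P_K$. Throughout, $\chi:\R\to[0,1]$ is a fixed smooth nonincreasing function, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. The equation is
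\begin{equation}\label{eq:nls}
 \dd u=\bigl(\ii L^{-2}\Delta u-\ii|u|^2u-\cD u\bigr)\dd t+\dd W,\qquad \cD=\gamma+\nu(-\Delta)^s.
\end{equation}
In the variable $Lx$, this is the usual NLS on a torus of side $2\pi L$, forced at the scale of the box. The noise is
\[
 W=\sum_{k\in\cK}b_ke_k\,(w_k^1+\ii w_k^2),\qquad b_k>0,
\]
where the $w_k^1,w_k^2$ are independent standard Brownian motions and $\cK\subset\Z^3$ is a finite set with \emph{at least two elements}. Put $b_k=0$ for $k\notin\cK$, and
\[
 \sigma=\sum b_k^2,\qquad K_f=\max_{k\in\cK}|k|.
\]
The noise injects wave action, or mass, $M=\|u\|^2$ at the rate $2\sigma$. The symbol $\E$ denotes integration against a stationary measure.

If $\nu=0<\gamma$, then $Lu(L^2t)$ solves the equation of \cite{LLS} with damping $L^2\gamma$. We use the following facts from \cite[Propositions A.2 and A.4]{LLS}. The equation is globally well posed in $H^1$, It\^o's formula holds for the energy, stationary measures on $H^1$ exist, and under each of them $\|u\|_{H^1}$ has moments of all orders. The stationary measure is unique when the differences of elements of $\cK$ generate $\Z^3$ \cite[Theorems 2.3 and 4.14]{LLS}, but we do not need this. If $\nu>0$, we take $s\ge3$ and work in $L^2$; see Appendix~\ref{app}.

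\subsection{The flux of wave action}
The mean rate at which the nonlinearity carries wave action out of the ball $|k|\le K$ is
\[
 \Pi(K)=2\,\E\la\ii|u|^2u,P_Ku\ra.
\]
Its counterpart in physical space is $\cS(\ell)$, the average over the sphere $|y|=\ell$ of
\begin{equation}\label{eq:structure}
 \E\int\bigl(|u(x+y)|^2-|u(x)|^2\bigr)\Ima\bigl(\overline{u(x)}\,u(x+y)\bigr)\dd x.
\end{equation}
Set $n_k=\E|\hat u_k|^2$ and $d_k=\gamma+\nu|k|^{2s}$. The following relations are of the type used in \cite{Bed,FV}.

\begin{lemma}\label{lem:balance}
For a stationary measure with $\E(\|u\|^2+\|u\|\|u\|_6^3)<\infty$, one has $\sum d_kn_k=\sigma$ and
\[
 \Pi(K)=2\sigma-2\sum_{|k|\le K}d_kn_k\quad(K\ge K_f),\qquad
 \cS(\ell)=2\sum_k(d_kn_k-b_k^2)\frac{\sin|k|\ell}{|k|\ell}.
\]
\end{lemma}

\begin{proof}
It\^o's formula for $|\hat u_k|^2$ gives
\[
 t_k:=2\,\E\Rea\bigl(-\ii\,(|u|^2u)^{\wedge}_k\,\overline{\hat u_k}\bigr)=2(d_kn_k-b_k^2),
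\]
and $\sum|t_k|<\infty$ by hypothesis. By Parseval's identity, $\sum t_k=0$, $\Pi(K)=-\sum_{|k|\le K}t_k$, and \eqref{eq:structure} equals $\sum t_k\cos(k\cdot y)$. Now average over $y$.
\end{proof}

\subsection{Main theorems}

\begin{theorem}[Friction, large box]\label{thm:friction}
There is an absolute constant $\Lambda_*$ with the following property. Let $\nu=0$ and $0<\gamma^2\le\sigma/\Lambda_*$. Let $L_j\to\infty$, and let $\mu_j$ be any stationary measure of \eqref{eq:nls} with $L=L_j$. After passing to a subsequence, there are $\Pi_*\in(0,2\sigma]$ and $K_j\to\infty$ such that
\begin{equation}\label{eq:friction-law}
 \lim_{K_0\to\infty}\limsup_{j\to\infty}\sup_{K_0\le K\le K_j}|\Pi_j(K)-\Pi_*|=0,
 \qquad
 \lim_{\ell\to0}\lim_{j\to\infty}\cS_j(\ell)=-\Pi_*.
\end{equation}
Along the whole sequence, the mean mass equals $\sigma/\gamma$ and the mean energy is bounded, while $\E_j|u|_\alpha^2\to\infty$ for every $\alpha>0$.
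\end{theorem}

\begin{theorem}[Hyperviscosity, fixed box]\label{thm:viscous}
Let $L=1$ and $s\ge3$. There are $\theta,\nu_0,C>0$, depending only on $s$ and the forcing, such that for $0<\nu\le\nu_0$ and $0\le\gamma\le\nu$ a stationary measure exists, and every stationary measure has the following properties.
\begin{enumerate}
\item[(i)] $(\E\|u\|^6)^{1/3}\le C\nu^{-1+\theta}$. In particular, $\nu\E\|u\|^2\to0$ as $\nu\to0$.
\item[(ii)] For $K\ge K_f$ and $\nu^{\theta/(8s)}\le\ell\le1$,
\[
 |\Pi(K)-2\sigma|\le CK^{2s}\nu^\theta,\qquad
 |\cS(\ell)+2\sigma|\le C\bigl(\ell^2+\nu^{\theta/(8s)}\bigr).
\]
\item[(iii)] Let $\mathcal I=\sum b_k^2|k|^2+2\sigma\E\|u\|^2$ be the rate at which the noise injects the energy $\frac12\|\nabla u\|^2+\frac14\|u\|_4^4$. The damping of the low modes removes only a small part of it:
\[
 \bigl|\E\la-\Delta u+|u|^2u,P_K\cD u\ra\bigr|\le CK^{2s+2}\nu^{3\theta/4}\,\mathcal I,\qquad K\ge1.
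\]
\end{enumerate}
\end{theorem}

\begin{remark}
If $\cK=\{k\}$ and $d_k>0$, the invariant line $\C e_k$ carries a stationary measure with $\Pi\equiv0$. Two forced modes are therefore necessary. Since all stationary measures are allowed, the flux laws also hold on $\T^1$ and $\T^2$, whose equations are invariant sectors of \eqref{eq:nls}.
\end{remark}

\section{A repulsion criterion and the cascade with friction}

Without dispersion, and after normalization, \eqref{eq:nls} reduces at each point to the oscillator
\[
 \dd z=F(z)\,\dd t+\dd w,\qquad F(z)=-z-\ii\Lambda|z|^2z,
\]
where $\Rea w$ and $\Ima w$ are independent standard Brownian motions. In this section we show that two such oscillators stay apart, however strongly their noises are correlated, and we deduce Theorem~\ref{thm:friction}.

\subsection{Two-point repulsion}
Let $z'$ be a second oscillator, driven by $cw+\sqrt{1-c^2}\,\tilde w$, where $\tilde w$ is an independent copy of $w$ and $0\le c<1$. In the variables $X=(z+z')/2$ and $Y=(z-z')/2$, the pair has generator
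\[
 \cG=\tfrac{1+c}4\Delta_X+\tfrac{1-c}4\Delta_Y-X\cdot\nabla_X-Y\cdot\nabla_Y+\Lambda\sV.
\]
Here $\sV$ is the Hamiltonian, hence divergence-free, vector field given by
\[
 \sV X=-\ii\bigl(|X|^2X+2|Y|^2X+Y^2\bar X\bigr),\qquad
 \sV Y=-\ii\bigl(|Y|^2Y+2|X|^2Y+X^2\bar Y\bigr).
\]
With $I=|X|^2+|Y|^2$ and $\omega=\arg(Y/X)$, these formulas give
\begin{equation}\label{eq:shear}
 \sV I=0,\qquad \sV\log|Y|=-|X|^2\sin2\omega,\qquad \sV\omega=-2\bigl(|X|^2-|Y|^2\bigr)\cos^2\omega.
\end{equation}

The point of the next proposition is that its constants do not depend on $c$.

\begin{proposition}\label{prop:repulsion}
There are absolute constants $\Lambda_*,c_*>0$ such that the following holds. If $\Lambda\ge\Lambda_*$, $0\le c<1$, and $\sP$ is a probability measure on $\C^2$ with $\int\cG\phi\,\dd\sP=0$ for all $\phi\in C_c^\infty$, then $\int|Y|^2\,\dd\sP\ge c_*$.
\end{proposition}

\begin{proof}
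The shear drives $\omega$ toward the zeros of the cosine, and the common noise forbids concentration there. There are three steps.

\emph{Step 1: moments.}
For an integer $p\ge1$, let $\phi'(I)=I^{p-1}\chi(I/n)$. Then $\phi(I)$ is a test function up to an additive constant, and
\[
 \cG\phi(I)\le2\chi(I/n)\,(pI^{p-1}-I^p).
\]
Letting $n\to\infty$ and arguing by induction gives $\int I^p\,\dd\sP\le p!$.

\emph{Step 2: Fisher information.}
We use a theorem of Bogachev and R\"ockner \cite{BR}; see also \cite[Section 3.1]{BKRS}. Suppose that a probability measure $\sP$ on $\R^n$ satisfies $\int(\Delta\phi+\mathbf b\cdot\nabla\phi)\,\dd\sP=0$ for all $\phi\in C_c^\infty$, with $|\mathbf b|\in L^2(\sP)$. Then $\sP$ has a density $f\in W^{1,1}$, and $\nabla f/f$ is the orthogonal projection of $\mathbf b$ onto the closure of the gradients of test functions in $L^2(\sP)$. In particular, $\int|\nabla f|^2/f=\int\mathbf b\cdot\nabla f$.

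By Step 1, the theorem applies to $\cG$ after a linear change of variables. The drift has divergence $-4$, and both $|\mathbf b|f$ and $|\mathbf b||\nabla f|$ are integrable. Integration by parts therefore gives
\[
 \frac{1+c}4\int\frac{|\nabla_Xf|^2}f+\frac{1-c}4\int\frac{|\nabla_Yf|^2}f=4,
\]
whatever the value of $\Lambda$. Hence $\|\nabla_Xf\|_1\le4$ and $\|\nabla_Yf\|_1\le4(1-c)^{-1/2}$. Apply the planar Sobolev inequality $\|g\|_2\le\|\nabla g\|_1$ in one variable at a time. For a measurable family of sets $E_Y\subset\C$ and for $t>0$, we obtain
\begin{equation}\label{eq:anticonc}
 \sP(X\in E_Y)\le4\sup_Y|E_Y|^{1/2},\qquad \sP\bigl(|Y|\le t\sqrt{1-c}\bigr)\le8t.
\end{equation}

\emph{Step 3: the shear.}
By Step 1 and \eqref{eq:anticonc}, we can fix absolute constants $a\in(0,1)$ and then $\tau_0>0$ such that
\[
 \sP(I<2a)+\sP(I>1/a)\le\tfrac18,\qquad \sP\bigl(|\cos\omega|\le\tau_0,\ I\le1/a\bigr)\le\tfrac18.
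\]
Let $\tau,\vartheta,c_*$ be small absolute constants, and suppose that $\int|Y|^2\dd\sP<c_*$. Put $r=\vartheta\sqrt{1-c}$ and
\[
 \Xi=\chi(aI)\,\bigl(1-\chi(I/a)\bigr)\,\chi(8|Y|^2/a)\,\bigl(1-\chi(|Y|/r)\bigr).
\]
On the support of $\Xi$ we have $I\le2/a$, $|Y|\ge r$ and $|X|^2-|Y|^2\ge a/2$. The set
\[
 \mathcal N=\{|Y|\le2r\}\cup\{|Y|^2\ge a/8\}
\]
has probability at most $16\vartheta+8c_*/a$, which we may assume is at most $1/4$. Thus $\int\Xi\cos^2\omega\,\dd\sP\ge\tau_0^2/2$. By \eqref{eq:shear}, $|\sV\Xi|\le Ca^{-1}\one_{\mathcal N}$, where $C$ denotes absolute constants.

Choose a smooth periodic function $\phi$ with $|\phi|\le C$, $|\phi'|\le C/\tau$, and $\phi'=-1$ wherever $|\cos\omega|\ge\tau$. Then $-\phi'\cos^2\omega\ge\cos^2\omega-C\tau$, so that on the support of $\Xi$
\[
 \sV\phi(\omega)\ge a\cos^2\omega-C\tau/a.
\]
The function $\Phi=\Xi\,\phi(\omega)$ belongs to $C_c^\infty$, and we can fix $\tau,\vartheta,c_*$ so small that
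\[
 \int\sV\Phi\,\dd\sP\ge\frac{a\tau_0^2}2-\frac Ca\bigl(\tau+\sP(\mathcal N)\bigr)\ge\frac{a\tau_0^2}4.
\]
For $i=1,2$ we have $|\nabla_X^i\Phi|\le C'$ and $|\nabla_Y^i\Phi|\le C'|Y|^{-i}$, with $C'$ depending only on $a$ and $\tau$. Since $(1-c)|Y|^{-2}\le\vartheta^{-2}$ on the support of $\Phi$, the function $(\cG-\Lambda\sV)\Phi$ is bounded by an absolute constant $C''$. Hence
\[
 0=\int\cG\Phi\,\dd\sP\ge\Lambda a\tau_0^2/4-C'',
\]
which is false for large $\Lambda$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:friction}}
The proof has three steps.

\emph{Step 1: reduction to positivity.}
Lemma~\ref{lem:balance} gives $\E_j\|u\|^2=\sigma/\gamma$ and $\Pi_j(K)=2\gamma\E_j\|Q_Ku\|^2$ for $K\ge K_f$. It\^o's formula for the energy gives
\begin{equation}\label{eq:energy}
 \gamma\,\E_j\bigl(L_j^{-2}\|\nabla u\|^2+\|u\|_4^4\bigr)=L_j^{-2}\sum b_k^2|k|^2+2\sigma^2/\gamma.
\end{equation}
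Pass to any subsequence along which each $n_k$ has a limit $n_k^\infty$, and set
\[
 \Pi_*=2\sigma-2\gamma\sum n_k^\infty\in[0,2\sigma].
\]
Then $\lim_j\Pi_j(K)$ decreases to $\Pi_*$ as $K\to\infty$. Monotonicity in $K$ and a diagonal choice of $K_j$ give the first limit in \eqref{eq:friction-law}. In the series for $\cS_j(\ell)$, the modes $|k|>K\ge K_f$ contribute at most $2\sigma/(K\ell)$. So we may let $j\to\infty$ termwise and then $\ell\to0$, which gives the second limit.

It remains to show that $\Pi_*>0$. This also proves the last assertion of the theorem, because a bound on $\E_j|u|_\alpha^2$ along a subsequence would force $\Pi_*=0$ there.

Suppose that $\Pi_*=0$. Replace $u(t)$ by $(\gamma/\sigma)^{1/2}u(t/\gamma)$ and $b_k$ by $b_k/\sqrt\sigma$. The equation becomes
\[
 \dd u=\bigl(\ii\delta_j\Delta u+F(u)\bigr)\dd t+\dd W,\qquad
 \delta_j=\frac1{\gamma L_j^2},\qquad \Lambda=\frac\sigma{\gamma^2}\ge\Lambda_*,\qquad \sum b_k^2=1.
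\]
Now $\E_j\|u\|^2=1$, the quantity $\E_j\|u\|_4^4$ is bounded by \eqref{eq:energy}, and
\begin{equation}\label{eq:tight}
 \lim_{K\to\infty}\lim_{j\to\infty}\E_j\|Q_Ku\|^2=0.
\end{equation}

\emph{Step 2: the low modes follow the oscillator.}
Let $S_N$ be the Fourier multiplier $\chi(|k|/N)$, which is bounded on $L^1$ and $L^4$ uniformly in $N$. Choose $N_j\to\infty$ with $\delta_jN_j^2\to0$, and put $v=S_{N_j}u$. For large $j$,
\[
 \dd v=(F(v)+\mathcal R)\,\dd t+\dd W,\qquad
 \mathcal R=\ii\delta_j\Delta v-\ii\Lambda\bigl(S_{N_j}(|u|^2u)-|v|^2v\bigr).
\]
Let $\tilde v=S_{N_j/6}u$. Since $S_{N_j}$ fixes $|\tilde v|^2\tilde v$, we can compare both cubic terms with this function and obtain
\[
 \|\mathcal R\|_1\le4\delta_jN_j^2\|u\|+C\Lambda\|u\|_4^2\,\|Q_{N_j/6}u\|.
\]
By \eqref{eq:tight}, $\E_j\|\mathcal R\|_1\to0$.

\emph{Step 3: contradiction with repulsion.}
Fix $K$ with $\lim_j\E_j\|Q_Ku\|^2<c_*/2$. Take distinct $k_1,k_2\in\cK$, let $y=t(k_1-k_2)$, and write
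\[
 \sum b_k^2e^{\ii k\cdot y}=ce^{\ii\alpha},\qquad c\ge0,\quad |\alpha|\le\pi.
\]
For small $t>0$ we have $c<1$ and $(K|y|+|\alpha|)^2<2c_*$. Fix such a $t$.

For every $x$, the processes $W(x)$ and $e^{-\ii\alpha}W(x+y)$ have the joint law of the two noises in the definition of $\cG$. Let $\sP_j$ be the law of
\[
 (z,z')=\bigl(v(x),e^{-\ii\alpha}v(x+y)\bigr),
\]
where $u$ has law $\mu_j$ and $x$ is uniform on $\T^3$. Since $F$ commutes with multiplication by $e^{-\ii\alpha}$, It\^o's formula and stationarity give
\[
 \Bigl|\int\cG\phi\,\dd\sP_j\Bigr|\le C_\phi\,\E_j\|\mathcal R\|_1\longrightarrow0,\qquad\phi\in C_c^\infty.
\]
The $\sP_j$ have bounded second moments, so they have a weak limit point $\sP$, and $\sP$ satisfies the hypothesis of Proposition~\ref{prop:repulsion}. On the other hand,
\[
 \int|Y|^2\dd\sP_j=\tfrac14\E_j\|v-e^{-\ii\alpha}v(\cdot+y)\|^2\le\tfrac14(K|y|+|\alpha|)^2+\E_j\|Q_Ku\|^2.
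\]
Hence $\int|Y|^2\dd\sP<c_*$, a contradiction. \qed

\section{The full flux law with hyperviscosity}

In this section $L=1$, $s\ge3$, $0<\nu\le1$, $0\le\gamma\le\nu$, and $\mu$ is a stationary measure. Constants implicit in $\lesssim$ and $O(\cdot)$ depend only on $s$ and the forcing. We compare the probability that the mass is of a given large size $A^2$ with the dissipation that occurs at that size. Stationarity is used through Lemma~\ref{lem:stationary}.

\subsection{Hydrodynamic variables}
Fix $A\ge1$ and set
\begin{gather*}
 U=u/A,\qquad m=\|U\|^2,\qquad \varrho=|U|^2,\qquad \eta=A(\varrho-m),\\
 J=\Ima(\bar U\nabla U),\qquad T=2\Rea(\nabla\bar U\otimes\nabla U).
\end{gather*}
On functionals of $U$, the generator and its carr\'e du champ are
\[
 \cL\Phi=\cH\Phi-\Phi'[\cD U]+\frac1{2A^2}\sum_g\Phi''[g,g],\qquad
 \Gamma(\Phi)=\frac1{A^2}\sum_g\Phi'[g]^2.
\]
Here $g$ runs over $b_ke_k$ and $\ii b_ke_k$, $k\in\cK$, and $\cH$ is the derivative along $\partial_tU=\ii\Delta U-\ii A^2\varrho U$. The local conservation laws of mass and momentum read
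\begin{equation}\label{eq:hydro}
 \cH m=0,\qquad \cH\eta=-2A\nabla\cdot J,\qquad \cH J=-mA\nabla\eta-\nabla\cdot\Sigma,
\end{equation}
where $\Sigma=T+\frac12(\eta^2-\Delta\varrho)\Id$. Since $\bar U\nabla U=\frac12\nabla\varrho+\ii J$,
\begin{equation}\label{eq:stress}
 mT-2J\otimes J=\tfrac12\nabla\varrho\otimes\nabla\varrho-(\varrho-m)T.
\end{equation}

We work on the set $\cW=\{\frac14\le m\le8\}$, with the notation
\begin{gather*}
 h=\|U\|_\infty,\qquad Z=|U|_s,\qquad \zeta=1+Z^2+\la\cD u,u\ra,\qquad \cZ=\E[\zeta\one_{\cW}],\\
 \cV=1+\tfrac12\|\nabla U\|^2+\tfrac14\|\eta\|^2+\tfrac12A^{-2}Z^2,\qquad \epsilon=A^{-1/2}+\nu^{1/2}.
\end{gather*}
Note that $\nu A^2Z^2\le\la\cD u,u\ra\le\zeta$.

The mass satisfies $\cL M=2\sigma-2\la\cD u,u\ra$ and $\Gamma(M)\le4\sigma M$. Thus, if $\phi'\ge0$ is smooth with compact support,
\begin{equation}\label{eq:mass}
 \E\bigl[\phi'(M)\la\cD u,u\ra\bigr]\le\sigma\,\E\bigl[\phi'(M)+M\max(\phi''(M),0)\bigr].
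\end{equation}
Take $\phi'=1$ on $[A^2/4,8A^2]$, supported in $[A^2/8,16A^2]$, with $|\phi''|\lesssim A^{-2}$. This gives
\begin{equation}\label{eq:Z}
 \cZ\lesssim\Bigl(1+\frac1{\nu A^2}\Bigr)\,\mu\bigl(A^2/8\le M\le16A^2\bigr).
\end{equation}
We also record that $|\cL m|\lesssim A^{-2}\zeta$ and $\Gamma(m)\lesssim A^{-2}$ on $\cW$.

The next lemma collects the interpolation bounds. Its last line is the main reason for the condition $s\ge3$.

\begin{lemma}\label{lem:elementary}
On $\cW$,
\begin{gather*}
 h\lesssim1+Z^{1/2},\qquad \|J\|+\|\varrho-m\|\lesssim h\|\nabla U\|\lesssim Z,\qquad \|\varrho-m\|\lesssim h,\\
 \|T\|+|\varrho|_2\lesssim h|U|_2,\qquad h^2|U|_2\lesssim\zeta,\qquad |J|_2+|\varrho|_3\lesssim hZ,\\
 \|\varrho-m\|_\infty\lesssim\bigl(A^{-1}\|\eta\|hZ\bigr)^{1/2},\qquad h\lesssim\cV^{1/3}.
\end{gather*}
\end{lemma}

\begin{proof}
For $0<\alpha\le3$ we have $|U|_\alpha\lesssim\min(Z,Z^{\alpha/3})$. We use Agmon's inequality $\|f\|_\infty\lesssim\|f\|^{1/2}|f|_3^{1/2}$ for $f$ of mean zero, Poincar\'e's inequality, and the Moser inequalities
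\[
 |f_1f_2|_\alpha\lesssim\|f_1\|_\infty|f_2|_\alpha+\|f_2\|_\infty|f_1|_\alpha,\qquad
 \bigl\||\nabla^iU||\nabla^{l}U|\bigr\|\lesssim h|U|_{i+l}.
\]
These give everything except the final bound. Since $A^{-1}\|\eta\|Z\lesssim\cV$, we have $h^2\le m+\|\varrho-m\|_\infty\lesssim1+(h\cV)^{1/2}$, and the final bound follows.
\end{proof}

\subsection{Localization}
Define the dissipation of $\cV$ by
\[
 \sD=\gamma\bigl(\|\nabla U\|^2+\|\eta\|^2+A^{-2}Z^2\bigr)+\nu|U|_{s+1}^2+\nu A^{-2}|U|_{2s}^2.
\]
Fix a smooth $\varphi:\R\to[0,1]$, equal to $1$ on $[1,2]$ and supported in $[\frac12,4]$. For $1\le R\le A^3$, put
\[
 \Theta=\varphi(m)\,\chi\bigl(\cV/(2R)\bigr),\qquad \cO_R=\{\tfrac12\le m\le4,\ \cV\le4R\}.
\]
The following lemma says that this cutoff varies slowly in the mean.

\begin{lemma}\label{lem:local}
For $1\le R\le A^3$,
\begin{equation}\label{eq:diss}
 \E[\sD\one_{\cO_R}]\lesssim R^{2/3}\cZ.
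\end{equation}
Let $\Phi$ be smooth on $\{m>0\}\subset H^s$, with $|\Phi|+\Gamma(\Phi)^{1/2}\le\mathsf a$ on $\cO_R$. If $\Theta\cL\Phi$ is bounded below by an integrable function, then
\begin{equation}\label{eq:local}
 \E[\Theta\cL\Phi]\lesssim\mathsf aR^{-1/3}\cZ.
\end{equation}
\end{lemma}

\begin{proof}
Conservation of mass and energy gives $\cH(\frac12\|\nabla U\|^2+\frac14\|\eta\|^2)=0$. Hence $|\cH\cV|\le|\varrho U|_sZ\lesssim h^2Z^2$. Next,
\[
 \cV'[V]=\la-\Delta U+A\eta U+A^{-2}(-\Delta)^sU,V\ra,
\]
so that
\[
 \bigl|\cV'[\cD U]-\sD\bigr|=\nu A^2\bigl|\la(\varrho-m)U,(-\Delta)^sU\ra\bigr|\lesssim h^2\nu A^2Z^2.
\]
Each $|g|$ is constant, so $\eta''[g,g]=0$. Also $\|\eta'[g]\|\lesssim A$ on $\cW$, and the It\^o term of $\cV$ is therefore $O(1)$. By Lemma~\ref{lem:elementary}, on $\cW$,
\begin{equation}\label{eq:LV}
 |\cL\cV+\sD|\lesssim\cV^{2/3}\zeta,\qquad \Gamma(\cV)\lesssim\cV.
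\end{equation}

Let $\tilde\varphi$ be a cutoff equal to $1$ on $[\frac12,4]$ and supported in $[\frac14,8]$. Using \eqref{eq:LV} and $A^{-1}\le R^{-1/3}$, we find
\[
 \cL\Bigl(\tilde\varphi(m)\frac{\cV}{R+\cV}\Bigr)=-\tilde\varphi(m)\frac{R\,\sD}{(R+\cV)^2}+O\bigl(R^{-1/3}\zeta\one_{\cW}\bigr).
\]
The left side has mean zero, which proves \eqref{eq:diss}. In the same way,
\[
 |\cL\Theta|\lesssim\bigl(R^{-1}\sD+R^{-1/3}\zeta\bigr)\one_{\cO_R},\qquad \Gamma(\Theta)^{1/2}\lesssim R^{-1/3}\one_{\cO_R}.
\]
Now \eqref{eq:local} follows from $\E\cL(\Theta\Phi)=0$, the product rule and \eqref{eq:diss}.
\end{proof}

\subsection{Equipartition}
A regular field could still have large or rough density fluctuations $\eta$. The next lemma excludes this in the mean, because the pressure converts such fluctuations into currents. Put
\[
 \cY_N=\|Q_N\eta\|^2+\|Q_NJ\|^2.
\]

\begin{lemma}\label{lem:equi}
For $1\le R\le A^3$ and $N\ge1$,
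\begin{align}
 \E\bigl[\varphi(m)\one_{\{\cV\ge R\}}\bigr]&\lesssim R^{-1/3}\cZ,\label{eq:tail}\\
 \E[\Theta\cY_N]&\lesssim R^2(N^{-3}+\epsilon)\cZ.\label{eq:high}
\end{align}
\end{lemma}

\begin{proof}
\emph{Step 1: a virial functional.}
For $N\ge0$, let $a_N=\nabla\Delta^{-1}Q_N\varrho$ and $G_N=\la a_N,J\ra$. Then
\[
 \|a_N\|_6\lesssim\|\nabla a_N\|\le\|\varrho-m\|.
\]
By \eqref{eq:hydro},
\begin{align*}
 \cH G_N={}&m\|Q_N\eta\|^2+\tfrac12\la Q_N\varrho,\eta^2\ra+\tfrac12\|\nabla Q_N\varrho\|^2\\
 &+\la\nabla a_N,T\ra-2\|\nabla\Delta^{-1}\nabla\cdot Q_NJ\|^2.
\end{align*}
With $f_N=\Delta^{-1}\nabla\cdot Q_NJ$, integration by parts gives
\[
 G_N'[V]=-2\la f_NU,V\ra+\Ima\int\bar V\bigl(2a_N\cdot\nabla U+U\,Q_N\varrho\bigr).
\]
Therefore $|G_N'[V]|\lesssim\mathsf g_N\|V\|$, where
\[
 \mathsf g_N=h\|f_N\|+\|\varrho-m\|\bigl(\|\nabla U\|_3+h\bigr).
\]
Since $|g|^2$ and $\Ima(\bar g\nabla g)$ are constant, only the cross term contributes to $G_N''[g,g]$, and it is $O(1+\|\nabla U\|)$ on $\cW$. Finally, $\|\cD U\|\lesssim\nu+\nu^{1/2}A\sD^{1/2}$. Altogether, on $\cO_R$,
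\begin{equation}\label{eq:LG}
\begin{split}
 \cL G_N\ge{}&m\|Q_N\eta\|^2+\tfrac12\la Q_N\varrho,\eta^2\ra-2\|Q_NJ\|^2-C\|\varrho-m\|\,h|U|_2\\
 &-C\mathsf g_N\bigl(\nu+\nu^{1/2}A\sD^{1/2}\bigr)-CA^{-2}\zeta.
\end{split}
\end{equation}
On $\cO_R$ we also have $h\lesssim R^{1/3}$, $Z\lesssim AR^{1/2}$ and $\|\varrho-m\|\lesssim A^{-1}R^{1/2}$. As $\|U\|_3\lesssim h^{1/3}$,
\begin{equation}\label{eq:Gsize}
 |G_N|\le\|a_N\|_6\|U\|_3\|\nabla U\|\lesssim A^{-1}R^{10/9},\qquad \Gamma(G_N)^{1/2}\lesssim A^{-1}\mathsf g_N.
\end{equation}
By \eqref{eq:diss}, $\E[(\zeta\sD)^{1/2}\one_{\cO_R}]\lesssim R^{1/3}\cZ$.

\emph{Step 2: all frequencies.}
Take $N=0$. Since $Q_0\varrho=\varrho-m\ge-m$, the first two terms in \eqref{eq:LG} add up to at least $\frac m2\|\eta\|^2$. Lemma~\ref{lem:elementary} gives $\mathsf g_0\lesssim hZ$, and $\nu^{1/2}AZ\le\zeta^{1/2}$. Hence, on $\cO_R$,
\[
 \cL G_0\ge\tfrac14\|\eta\|^2-C\zeta-CR^{1/3}(\zeta\sD)^{1/2}.
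\]
By \eqref{eq:Gsize} and $A^{-1}\le R^{-1/3}$, we may take $\mathsf a=CR^{5/6}$ in \eqref{eq:local}. This yields $\E[\Theta\|\eta\|^2]\lesssim R^{2/3}\cZ$.

Now $\cV\le\frac14\|\eta\|^2+C\zeta$, and $\Theta=\varphi(m)$ where $\cV\le2R$. So
\[
 \E\bigl[\varphi(m)\one_{\{R\le\cV\le2R\}}\bigr]\lesssim R^{-1/3}\cZ.
\]
Summing this dyadically covers the range $R\le\cV\le A^3$. On $\cW$ we have $\cV\lesssim A^2h^2+\zeta\lesssim A^2\zeta^{1/2}+\zeta$, so $\cV\ge A^3$ implies $\zeta\gtrsim A^2$. This event contributes $O(A^{-2}\cZ)$, and \eqref{eq:tail} follows.

\emph{Step 3: high frequencies.}
Let $N\ge1$. On $\cO_R$, Lemma~\ref{lem:elementary} gives
\begin{gather*}
 \|Q_NJ\|\lesssim N^{-2}hZ,\qquad \|f_N\|\lesssim N^{-3}hZ,\qquad \|\varrho-m\|\,h|U|_2\lesssim A^{-1}R\zeta,\\
 |\la Q_N\varrho,\eta^2\ra|\le\|\eta\|^2\|\varrho-m\|_\infty\lesssim A^{-1/2}R^2\zeta,\\
 \mathsf g_N\lesssim R\bigl((N^{-3}+A^{-1})Z+A^{-1}\bigr).
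\end{gather*}
Inserting these bounds in \eqref{eq:LG}, we obtain
\[
 \cL G_N\ge\tfrac12\cY_N-C(N^{-3}+\epsilon)\bigl(R^2\zeta+R(\zeta\sD)^{1/2}\bigr).
\]
By \eqref{eq:Gsize}, we may apply \eqref{eq:local} with $\mathsf a=CR^{3/2}(N^{-3}+A^{-1})$. This proves \eqref{eq:high}.
\end{proof}

\subsection{The balance of acoustic energy}
We now show that a large mass is improbable unless it comes with a large value of $\zeta$.

\begin{proposition}\label{prop:key}
There are $\beta\in(0,1)$ and $\nu_0>0$ such that, for $\nu\le\nu_0$ and $A\ge\nu^{-1/4}$,
\[
 \mu\bigl(A^2\le M\le2A^2\bigr)\lesssim\nu^\beta\cZ.
\]
\end{proposition}

\begin{proof}
Let $B=\nu^{-3\beta}$, $R=B^4$ and $K=B^{26}$. Below, $c$ denotes finitely many exponents that depend only on $s$. Since $\epsilon\le2\nu^{1/8}$, we can choose $\beta$ so small that $R\le A^3$ and $B^c\epsilon\le2B^{-1}$ for all of them. We then take $\nu_0$ small, so that $B$ is large. All pointwise estimates are made on $\cO_R$.

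Set $p=P_K\eta$ and $q=P_KJ$, so that $\|p\|+\|q\|\lesssim R$. Define the low-frequency energy
\[
 \cE=\frac14\|p\|^2+\frac1{2m}\|q\|^2-\frac1{2m^2A}\int p|q|^2.
\]
It is a smooth function of $m$ and of the $O(K^3)$ Fourier coefficients of $p$ and $q$, with first and second derivatives of size $O(B^c)$. The cubic term is $O(B^c/A)$, hence at most $1$ in absolute value.

\emph{Step 1: the flux is small.}
By \eqref{eq:hydro},
\[
 \cH p=-2A\nabla\cdot q,\qquad \cH q=-mA\nabla p-P_K\nabla\cdot\Sigma.
\]
Moreover $\|P_K\nabla\cdot\Sigma\|_\infty\lesssim B^c$, because $\|T\|_1+\|\eta\|^2+\|\varrho\|_1\lesssim R$. In the derivative of the quadratic part of $\cE$ the terms of order $A$ cancel, leaving $m^{-1}\la\nabla q,\Sigma\ra$. For the cubic part,
\begin{align*}
 \cH\Bigl(\frac1{2m^2A}\int p|q|^2\Bigr)
 &=-\frac1{m^2}\int|q|^2\,\nabla\cdot q+\frac1{2m}\int p^2\,\nabla\cdot q+O(B^c/A)\\
 &=\frac1m\Bigl\la\nabla q,\frac2mq\otimes q+\frac12p^2\Id\Bigr\ra+O(B^c/A).
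\end{align*}
By \eqref{eq:stress} and $\|\nabla\varrho\|^2\le\|\varrho-m\||\varrho|_2$,
\[
 \|mT-2J\otimes J\|_1\lesssim\|\varrho-m\|\,h|U|_2\lesssim A^{-1}R\zeta.
\]
Also $\la\nabla\cdot q,\Delta\varrho\ra=A^{-1}\la\Delta\nabla\cdot q,p\ra=O(B^c/A)$. Thus
\begin{equation}\label{eq:HE}
 \cH\cE=\frac2{m^2}\la\nabla q,J\otimes J-q\otimes q\ra+\frac1{2m}\la\nabla\cdot q,\eta^2-p^2\ra+O(B^c\zeta/A).
\end{equation}

Let $f$ stand for $\eta$ or $J$. Write $f=f_1+f_2+f_3$, with $f_1=P_{K/2}f$ and $f_3=Q_Kf$, and split $q=q_1+q_2$ in the same way. Each term of the two pairings in \eqref{eq:HE} has the form $\int\nabla q_i\,f_l\,f_3$. The term with $i=l=1$ vanishes, by the supports of the Fourier transforms. By Bernstein's inequality, the others are bounded by
\[
 \|\nabla q\|_\infty\bigl(\|f_2\|+\|f_3\|\bigr)\|f_3\|+\|\nabla q_2\|\,\|f_1\|_\infty\|f_3\|\lesssim K^{5/2}R\,\cY_{K/2}.
\]
Hence
\begin{equation}\label{eq:flux}
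 |\cH\cE|\lesssim K^{5/2}R\,\cY_{K/2}+B^c\epsilon\,\zeta.
\end{equation}

\emph{Step 2: the damping is small.}
The friction multiplies $m$, $p$ and $q$ by $-2\gamma$, and so contributes $O(\nu B^c)$ to $\cL\cE$. Let $V=\nu(-\Delta)^sU$. Then $|m'[V]|\le2\zeta/A^2$. For $|k|\le K$ we have $|e_{\pm k}f|_s\lesssim K^s(\|f\|+|f|_s)$. Moving $s$ derivatives from $V$ to the other factor therefore gives
\begin{align*}
 |\hat\eta_k'[V]|&\lesssim K^s\nu A(1+Z)Z\lesssim K^s\nu^{1/2}\zeta,\\
 |\hat J_k'[V]|&\lesssim K^s\nu(1+Z)|U|_{s+1}\lesssim K^s\nu^{1/2}(\zeta\sD)^{1/2}.
\end{align*}
Consequently,
\begin{equation}\label{eq:damp}
 |\cE'[\cD U]|\lesssim B^c\epsilon\,(\zeta+\sD).
\end{equation}

\emph{Step 3: the input is of order one.}
In the direction $g/A$, the first derivatives of $m$ and $q$ are $O(B^c/A)$, and the second derivatives of $m$, $p$ and $q$ are $O(B^c/A^2)$. The first derivative of $p$ is $2\xi_g$, where $\xi_g=(P_K-P_0)\Rea(\bar Ug)$. Hence
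\[
 \frac1{2A^2}\sum_g\cE''[g,g]=\sum_g\|\xi_g\|^2+O(B^c/A),\qquad \Gamma(\cE)\lesssim\|p\|^2+1.
\]
Pairing $g=b_ke_k$ with $\ii b_ke_k$, we find
\[
 \sum_g\|\xi_g\|^2=\sum_{k\in\cK}b_k^2\sum_{0<|l-k|\le K}|\hat U_l|^2\ge\kappa\|P_{K/2}U\|^2,
 \qquad \kappa=\sigma-\max_kb_k^2.
\]
Here $\kappa>0$ because two modes are forced. Since $\|Q_{K/2}U\|^2\le32R/K^2\le\frac14$ and $m\ge\frac12$, the input is at least $\kappa/4$.

\emph{Step 4: conclusion.}
Let $\psi(0)=0$ and $\psi'(x)=\chi(x/B)$. Where $\cE\le2B$ we have $\|p\|^2\lesssim B$, and hence $\Gamma(\cE)\lesssim B$. Therefore
\[
 |\psi(\cE)|+\Gamma(\psi(\cE))^{1/2}\lesssim B,\qquad |\psi''(\cE)|\,\Gamma(\cE)\lesssim\one_{\{\cE\ge B\}}.
\]
Combining \eqref{eq:flux}, \eqref{eq:damp} and Step 3 gives
\[
 \cL\psi(\cE)\ge\frac\kappa4-C\one_{\{\cE\ge B\}}-CK^{5/2}R\,\cY_{K/2}-CB^c\epsilon\,(\zeta+\sD).
\]
Since $\cE\le\cV+C\zeta$, the bound \eqref{eq:tail} and Markov's inequality give $\E[\Theta\one_{\{\cE\ge B\}}]\lesssim B^{-1/3}\cZ$. Now \eqref{eq:local}, \eqref{eq:diss} and \eqref{eq:high} yield
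\[
 \E\Theta\lesssim\bigl(BR^{-1/3}+B^{-1/3}+R^3K^{-1/2}+B^c\epsilon\bigr)\cZ\lesssim B^{-1/3}\cZ.
\]
Finally, $\mu(1\le m\le2)\le\E\Theta+\E[\varphi(m)\one_{\{\cV\ge R\}}]$, and \eqref{eq:tail} bounds the last term.
\end{proof}

\subsection{Proof of Theorem \ref{thm:viscous}}
Let $\theta=\beta/2$ and $M_0=\nu^{-1+\theta}$. If $A^2\ge M_0$, then $A\ge\nu^{-1/4}$, and Proposition~\ref{prop:key} and \eqref{eq:Z} give
\[
 \mu\bigl(A^2\le M\le2A^2\bigr)\lesssim\nu^\theta\,\mu\bigl(A^2/8\le M\le16A^2\bigr).
\]
Sum over $A^2=2^ix$, $i\ge0$, where $x\ge M_0$. The intervals on the right overlap boundedly, so $\mu(M\ge x)\le C_1\nu^\theta\mu(M\ge x/8)$. By iteration,
\begin{equation}\label{eq:masstail}
 \mu\bigl(M\ge8^jM_0\bigr)\le(C_1\nu^\theta)^{j+1},\qquad j\ge0.
\end{equation}
Decrease $\nu_0$ so that $C_1\nu^\theta\le8^{-4}$. Then (i) follows.

Taking $\phi'=\chi(M/n)$ in \eqref{eq:mass} and letting $n\to\infty$ gives $\E\la\cD u,u\ra\le\sigma$. By Agmon's inequality,
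\[
 \|u\|\|u\|_6^3\le M\|u\|_\infty^2\lesssim M^2+M^{3/2}|u|_s.
\]
The right side is integrable, so Lemma~\ref{lem:balance} applies. By (i),
\[
 \sum_{|k|\le K}d_kn_k\le2\nu K^{2s}\,\E M\lesssim K^{2s}\nu^\theta,
\]
which is the first estimate in (ii). The formula for $\cS$ then gives
\[
 |\cS(\ell)+2\sigma|\lesssim\ell^2+K^{2s}\nu^\theta+(K\ell)^{-1},
\]
and we choose $K=\nu^{-\theta/(4s)}$.

For (iii), we use $\|P_K\cD u\|_\infty\lesssim\nu K^{2s+3/2}M^{1/2}$ and $\|u\|_3^3\lesssim M^{3/2}+M^{5/4}|u|_s^{1/2}$. By H\"older's inequality, the left side of (iii) is at most
\[
 CK^{2s+2}\Bigl(\nu\E M+\nu\E M^2+(\nu\E M^2)^{3/4}\bigl(\nu\E[M|u|_s^2]\bigr)^{1/4}\Bigr).
\]
Taking $\phi'=M\chi(M/n)$ in \eqref{eq:mass} gives $\nu\E[M|u|_s^2]\le2\sigma\E M$. Fix an integer $j\ge2/\theta$. By \eqref{eq:masstail}, $\E[M^2\one_{\{M\ge8^jM_0\}}]\lesssim1$, so that $\nu\E M^2\lesssim\nu^\theta(1+\E M)$. Since $\cK$ contains a nonzero mode, $1+\E M\lesssim\mathcal I$. This proves (iii).

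It remains to prove existence. For $\gamma>0$, the It\^o identity for $M$ bounds the time averages of the mean of $\|u\|_{H^s}^2$, and the Krylov--Bogoliubov argument applies in $L^2$. For fixed $\nu$, part (i) and the bound $\E\la\cD u,u\ra\le\sigma$ control $\E\|u\|_{H^s}^2$ uniformly in $\gamma\in(0,\nu]$. These measures are therefore tight in $L^2$. By Lemma~\ref{lem:wellposed}, any limit point as $\gamma\to0$ is stationary for $\gamma=0$. \qed

\appendix
\section{Analytic facts for the hyperviscous equation}\label{app}

Here $\nu>0$, $\gamma\ge0$ and $s\ge3$. The first lemma is standard parabolic theory.

\begin{lemma}\label{lem:wellposed}
For $u_0\in L^2$, equation \eqref{eq:nls} has a unique global solution in $C([0,\infty);L^2)\cap L^2_{\rm loc}([0,\infty);H^s)$. It depends continuously in probability on $(u_0,\gamma)$, and for $t>0$ it is continuous with values in every $H^\alpha$.
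\end{lemma}

\begin{proof}
The linear flow maps data in $H^\alpha$ and sources in $L^1_tH^\alpha$ to $C_tH^\alpha\cap L^2_tH^{\alpha+s}$. By Agmon's inequality, on an interval of length $\tau$,
\[
 \||u|^2u\|_{L^1_tL^2}\le C\tau^{1/2}\|u\|_{L^\infty_tL^2}^2\|u\|_{L^2_tH^s},
\]
and differences satisfy the corresponding trilinear bound. A contraction argument for $u-W$ gives a local solution, depending continuously on $(u_0,\gamma)$, with a lifespan controlled by $\|u_0\|$ and the noise path. The It\^o identity for $M$ excludes blow-up. Finally, $\||u|^2u\|_{H^\alpha}\le C\|u\|_\infty^2\|u\|_{H^\alpha}$ and $\|u\|_\infty^2$ is locally integrable in time. So $H^\alpha$ regularity persists, and it improves to $H^{\alpha+s}$ at almost every later time. Iterating proves the last claim.
\end{proof}

The second lemma lets us use stationarity without knowing any moments in advance.

\begin{lemma}\label{lem:stationary}
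Let $\mu$ be stationary, and let $\Psi$ be a bounded smooth function on $H^s$. If $\cL\Psi$ is bounded above or below by a $\mu$-integrable function, then $\cL\Psi$ is integrable and $\E\cL\Psi=0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:wellposed}, a stationary solution is continuous in every $H^\alpha$, so It\^o's formula applies on the time interval $[1,2]$. Let $\tau_n\ge1$ be localizing stopping times increasing to infinity. By bounded convergence and stationarity,
\[
 \E\int_1^{2\wedge\tau_n}\cL\Psi(u_t)\,\dd t=\E\Psi(u_{2\wedge\tau_n})-\E\Psi(u_1)\longrightarrow0.
\]
Subtract the integrable one-sided bound and apply monotone convergence.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Bax} P. H. Baxendale, \emph{Lyapunov exponents and shear-induced chaos for a Hopf bifurcation with additive noise}, arXiv:2312.03962.
\bibitem{Bed} J. Bedrossian, \emph{A note on cascade flux laws for the stochastically-driven nonlinear Schr\"odinger equation}, arXiv:2306.03251.
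\bibitem{BBP1} J. Bedrossian, A. Blumenthal and S. Punshon-Smith, \emph{Lagrangian chaos and scalar advection in stochastic fluid mechanics}, J. Eur. Math. Soc. 24 (2022).
\bibitem{BBP2} J. Bedrossian, A. Blumenthal and S. Punshon-Smith, \emph{A regularity method for lower bounds on the Lyapunov exponent for stochastic differential equations}, Invent. Math. 227 (2022).
\bibitem{BCPW} J. Bedrossian, M. Coti Zelati, S. Punshon-Smith and F. Weber, \emph{Sufficient conditions for dual cascade flux laws in the stochastic 2d Navier--Stokes equations}, arXiv:1905.03299.
\bibitem{BKRS} V. I. Bogachev, N. V. Krylov, M. R\"ockner and S. V. Shaposhnikov, \emph{Fokker--Planck--Kolmogorov Equations}, Amer. Math. Soc., 2015.
\bibitem{BR} V. I. Bogachev and M. R\"ockner, \emph{Regularity of invariant measures on finite and infinite dimensional spaces and applications}, J. Funct. Anal. 133 (1995).
\bibitem{BK} A. Boritchev and S. Kuksin, \emph{One-Dimensional Turbulence and the Stochastic Burgers Equation}, Amer. Math. Soc., 2021.
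\bibitem{CE} D. Chemnitz and M. Engel, \emph{Positive Lyapunov exponent in the Hopf normal form with additive noise}, arXiv:2212.06547.
\bibitem{CCFS} A. Cheskidov, P. Constantin, S. Friedlander and R. Shvydkoy, \emph{Energy conservation and Onsager's conjecture for the Euler equations}, Nonlinearity 21 (2008).
\bibitem{CET} P. Constantin, W. E and E. S. Titi, \emph{Onsager's conjecture on the energy conservation for solutions of Euler's equation}, Comm. Math. Phys. 165 (1994).
\bibitem{DH} Y. Deng and Z. Hani, \emph{Full derivation of the wave kinetic equation}, Invent. Math. 233 (2023).
\bibitem{FV} G. Falkovich and N. Vladimirova, \emph{Cascades in nonlocal turbulence}, arXiv:1411.3060.
\bibitem{FGT} C. Foias, C. Guillop\'e and R. Temam, \emph{New a priori estimates for Navier--Stokes equations in dimension 3}, Comm. Partial Differential Equations 6 (1981).
\bibitem{GH} R. Grande and Z. Hani, \emph{Rigorous derivation of damped-driven wave turbulence theory}, arXiv:2407.10711.
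\bibitem{HK} G. Huang and S. Kuksin, \emph{On the energy transfer to high frequencies in the damped/driven nonlinear Schr\"odinger equation}, arXiv:2006.11518.
\bibitem{Kuk} S. Kuksin, \emph{Spectral properties of solutions for nonlinear PDEs in the turbulent regime}, Geom. Funct. Anal. 9 (1999).
\bibitem{Lions} P.-L. Lions, \emph{Mathematical Topics in Fluid Mechanics, Vol. 2: Compressible Models}, Oxford Univ. Press, 1998.
\bibitem{LLS} R. Liu, K. Lu and L. Shi, \emph{Polynomial mixing for the 3D damped cubic nonlinear Schr\"odinger equation with degenerate noise}, arXiv:2609.08645.
\bibitem{LLW} R. Liu, K. Lu and Z. Wang, \emph{Mixed third-order flux laws for dual cascade in the stochastic SQG equation}, arXiv:2606.26788.
\bibitem{PNO} D. Proment, S. Nazarenko and M. Onorato, \emph{Sustained turbulence in the three-dimensional Gross--Pitaevskii model}, arXiv:1008.0096.
\bibitem{ZLF} V. E. Zakharov, V. S. L'vov and G. Falkovich, \emph{Kolmogorov Spectra of Turbulence I}, Springer, 1992.
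\end{thebibliography}

\end{document}
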